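\documentclass[reqno,12pt]{amsart}
\usepackage{amsmath,amsfonts,amssymb}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{remark}[thm]{Remark}
\newtheorem{example}[thm]{Example}
\numberwithin{equation}{section}

\newcommand{\R}{{\mathbb R}}
\newcommand{\C}{{\mathbb C}}
\newcommand{\Sp}{{\mathbb S}}
\newcommand{\cU}{{\mathcal U}}
\newcommand{\cP}{{\mathcal P}}
\newcommand{\cL}{{\mathcal L}}
\newcommand{\cV}{{\mathcal V}}
\newcommand{\bx}{{\mathbf x}}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\Res}{Res}

\title[Transcendence of Coulombic eigenfunctions]{Differential
transcendence of the eigenfunctions of many-electron atoms and
molecules}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that many-electron wave functions have no closed form. For
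every atom with at least three electrons, and every molecule with at
least two, no eigenfunction is differentially algebraic: along almost
every line in configuration space it satisfies no algebraic
differential equation. The same holds for the ground state of helium,
and for every discrete eigenstate of a two-electron atom which does not
decay at the largest rate allowed by the Froese--Herbst theorem.
\end{abstract}

\maketitle

\section{Introduction and results}

Consider $N$ electrons in the field of $M$ nuclei with charges $Z_k>0$,
fixed at distinct points $R_k\in\R^3$. Their Hamiltonian is
\begin{equation}\label{H}
 H=\sum_{j=1}^N\Big(-\Delta_j-\sum_{k=1}^M\frac{Z_k}{|x_j-R_k|}\Big)
   +\sum_{1\le i<j\le N}\frac1{|x_i-x_j|}.
\end{equation}
We write $\bx=(x_1,\dots,x_N)$ and study solutions of
\begin{equation}\label{eigen}
 H\psi=E\psi,\qquad E\in\R,\qquad
 0\ne\psi\in W^{2,2}_{\rm loc}(\R^{3N}).
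\end{equation}
They are real analytic on the connected open set $\Omega$ where no
denominator in \eqref{H} vanishes.

For $N=1$ and $M\le2$ the eigenfunctions are found by separation of
variables. For $N\ge2$ no eigenfunction is known explicitly, and their
properties have to be obtained indirectly. Examples are the results of
Fournais, M.~and T.~Hoffmann-Ostenhof and S\o rensen on positivity and
decay of the density \cite{FHHS}, and on the singularities at
collisions \cite{FHHS05,FHHS09}.

It is commonly said that already the helium atom cannot be solved
exactly. To our knowledge this has only been shown for particular
forms of the solution. Bartlett, Gibbons and Dunn \cite{BGD} ruled out
a power series in the three distances. Fock \cite{Fock} then proposed
a series with logarithms, whose convergence was studied in
\cite{Morgan} and whose second order term was summed in \cite{GAM}. We
shall exclude all closed forms, in the sense in which H\"older
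\cite{Holder} excluded them for the gamma function.

An analytic function on a connected open set is called
\emph{differentially algebraic} if the field generated by the function
and all its partial derivatives has finite transcendence degree over
$\C$.

\begin{remark}\label{rem:class}
This class is closed under arithmetic operations, complex conjugation,
composition, differentiation, taking primitives and solving implicit
equations; see \cite{Ostrowski,Rubel} for background. It contains
every solution of an algebraic ordinary differential equation, and
every holonomic function. Hence it contains every finite expression
built from the coordinates and the distances by means of elementary,
hypergeometric, spheroidal, Heun, elliptic, polylogarithmic or
Painlev\'e functions, with arbitrary constant parameters. In
particular the bound states of hydrogen and of ${\rm H}_2^+$ are
differentially algebraic. The class is not closed under infinite sums
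or general definite integrals, and we make no claim about
representations of that kind.
\end{remark}

Our first result covers all systems with $N\ge2$ except the
two-electron atoms.

\begin{thm}\label{thm:main}
Suppose that $N\ge3$, or that $N=2$ and $M\ge2$. Let $\psi$ satisfy
\eqref{eigen}.

Then $\psi$ is not differentially algebraic.
\end{thm}

\begin{remark}
\(\,\)
\begin{enumerate}
\item[\rm(i)] No symmetry or decay is assumed. The theorem applies to
ground states in every spin sector, to excited states and to scattering
states, for all values of the charges.
\item[\rm(ii)] The conclusion remains true if we regard as known
\emph{all} functions which, near a suitable collision point, are
analytic in the coordinates and the distances; see
Proposition~\ref{prop:local}.
\end{enumerate}
\end{remark}

With two electrons and one centre the answer depends on the external
potential: in a harmonic well, two electrons with Coulomb repulsion do
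have elementary eigenfunctions at certain frequencies \cite{Taut}. For
the atom the obstruction comes from the decay at infinity. As in
\cite{FHHS}, put
\begin{equation}\label{alpha}
 \alpha_0=\sup\big\{\alpha\,\big|\,e^{\alpha|\bx|}\psi\in
 L^2(\R^{3N})\big\}.
\end{equation}
By the theorem of Froese and Herbst \cite{FH}, if $E$ is a discrete
eigenvalue, then $\alpha_0>0$ and $\alpha_0^2+E$ is a threshold. In
particular $\alpha_0^2\le|E|$.

\begin{thm}\label{thm:helium}
Let $N=2$ and $M=1$, and let $\psi\in L^2(\R^6)$ be an eigenfunction
with eigenvalue $E<\inf\sigma_{\rm ess}(H)$. Suppose that
$\alpha_0^2\ne|E|$.

Then $\psi$ is not differentially algebraic. In particular, the ground
state of helium is not differentially algebraic.
\end{thm}

\begin{remark}\label{rem:helium}
\(\,\)
\begin{enumerate}
\item[\rm(i)] For the ground state, which is positive, it is known
that $\alpha_0^2=\inf\sigma_{\rm ess}(H)-E<|E|$; see \cite{AHHM,CS}.
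This gives the last statement. We expect that $\alpha_0^2=|E|$ never
occurs, but we do not prove this. Embedded eigenvalues of
two-electron atoms are not treated either.
\item[\rm(ii)] The outer electron sees the charge $Z-1$, and this
fixes the power of $|x_1|$ in the decay law. Analytic continuation
changes the sign of $|x_1-x_2|$, and the continued equation requires
the power belonging to $Z+1$. The proof shows that no closed formula
can accommodate both.
\end{enumerate}
\end{remark}

Both theorems can be stated in terms of ordinary differential
equations.

\begin{cor}\label{cor:lines}
Let $\psi$ be as in Theorem~\ref{thm:main} or
Theorem~\ref{thm:helium}.

Then for almost all $(\bx,\mathbf v)\in\Omega\times\R^{3N}$, the
function $f(t)=\psi(\bx+t\mathbf v)$ satisfies near $t=0$ no equation
$F(t,f,f',\dots,f^{(m)})=0$ with a non-zero complex polynomial $F$.
\end{cor}

\section{Discussion and proof of a criterion}\label{sec:crit}

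\subsection{Discussion and examples}
We shall expand $\psi$ along rays, either towards a collision or
towards infinity. The coefficients are multivalued functions of a
ratio $\tau$ of two distances. A differential equation along the rays
forces them into a finitely generated field; arguments of this type
are classical \cite{Ostrowski,RG}. We show that their monodromy is too
complicated for that. The use of monodromy to disprove solvability is
familiar from \cite{Khovanskii} and, in classical mechanics, from
\cite{Ziglin}.

Let $\gamma,\gamma'$ be two loops in $\C$ with a common base point,
and let $T,T'$ denote analytic continuation along them. A holomorphic
germ at the base point has \emph{depth at most $k$} if it can be
continued along all products of the two loops, and is annihilated by
every product of $k+1$ factors taken from $T-1$ and $T'-1$. The germs
of finite depth form an algebra $\cU$, which contains $\C[\tau]$ and
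is closed under differentiation and taking primitives. On $\cU$ the
automorphisms $T,T'$ are locally unipotent, so
\[
 D=\log T,\qquad D'=\log T'
\]
are derivations of $\cU$. They commute with $d/d\tau$. Define further
derivations by
\begin{equation}\label{delta}
 \delta_0=D',\qquad \delta_{k+1}=D\delta_k-\delta_kD.
\end{equation}
Then $\delta_k$ annihilates all germs of depth at most $k$.

Let $x$ and $L$ be indeterminates, where $L$ stands for $\ln x$. On
$\cU[L][[x]]$ we let $\delta_k$ act on the coefficients, and we put
$\theta=x\partial_x+\partial_L$.

\begin{prop}\label{prop:crit}
Let $y\in\cU[L][[x]]$, and suppose that $\delta_ky\ne0$ for infinitely
many $k$.

Then $F(y,\theta y,\dots,\theta^my)\ne0$ for every non-zero polynomial
$F$ with coefficients in $\C[\tau][[x]]$.
\end{prop}

In the following examples $\gamma$ encircles $0$ and $\gamma'$
encircles $1$.

\begin{example}
The series $y=\sum_nx^n(\ln\tau)^n/n!$ has coefficients of unbounded
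depth, yet it is the elementary function $\tau^x$. Here $\delta_ky=0$
for all $k$. So the presence of arbitrarily high powers of a logarithm,
as in Fock's series, is no obstruction to a closed form.
\end{example}

\begin{example}
For $y=\sum_{n\ge1}x^n\,{\rm Li}_n(\tau)$ we have $Dy=0$, while
$D'{\rm Li}_n$ is a non-zero multiple of $(\ln\tau)^{n-1}$. Hence
$\delta_ky=D^kD'y\ne0$ for all $k$. Helium follows this pattern.
\end{example}

\subsection{Proof of Proposition~\ref{prop:crit} and
Corollary~\ref{cor:lines}}

\begin{proof}[Proof of Proposition~\ref{prop:crit}]
Write $y=\sum x^ny_n$ and $F[y]=F(y,\dots,\theta^my)$, and suppose that
$F[y]=0$. Let $F_0,\dots,F_m$ be the first partial derivatives of $F$.
Replacing $F$ by one of its derivatives if necessary, we may assume
that not all $F_j[y]$ vanish. Let $x^v$ be the lowest power of $x$
occurring in any $F_j[y]$, and let $c_j\in\cU[L]$ be its coefficient in
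$F_j[y]$. For $n>v$, Taylor's formula gives
\begin{equation}\label{ost}
 \sum_jc_j\,(n+\partial_L)^jy_n
 =-\Big(\text{coefficient of $x^{n+v}$ in }
   F\Big[\sum_{k<n}x^ky_k\Big]\Big).
\end{equation}
The operator on the left multiplies the leading coefficient of a
polynomial in $L$ by a fixed non-zero polynomial in $n$. It is therefore
injective for $n$ larger than some $n_1\ge v$. For these $n$,
\eqref{ost} is a uniquely solvable linear system for the coefficients
of $y_n$, defined over the field generated by $\C(\tau)$ and the
coefficients of $y_0,\dots,y_{n-1}$.

By induction, all coefficients of $y$ are rational functions of $\tau$
and of the finitely many coefficients of $y_0,\dots,y_{n_1}$. For large
$k$ the derivation $\delta_k$ annihilates these generators. Hence
$\delta_ky=0$, a contradiction.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:lines}, given the theorems]
If $f$ satisfies an algebraic differential equation, then its
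derivatives generate a field of finite transcendence degree over
$\mathbb Q$. So $F(f,\dots,f^{(m)})=0$ for a non-zero polynomial $F$
with integer coefficients \cite{RG}. There are countably many such $F$.
If the corollary fails, then for one of them the analytic function
$F(\psi,\partial_{\mathbf v}\psi,\dots,\partial_{\mathbf v}^m\psi)$ of
$(\bx,\mathbf v)$ vanishes on a set of positive measure, and hence
identically.

For each coordinate direction $j$, take such an equation of least order
$m_j$, and of least degree among those. Differentiating it expresses
$\partial_j^{m_j+1}\psi$ rationally in
$\psi,\dots,\partial_j^{m_j}\psi$. By induction on the order, every
derivative of $\psi$ is then a rational function of the
$\partial^\beta\psi$ with $\beta_j\le m_j$ for all $j$. So $\psi$ is
differentially algebraic, contrary to the theorems.
\end{proof}

\section{Proof of transcendence at a double collision}\label{sec:double}

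We work near a point at which two collisions take place
simultaneously. If $M\ge2$, put $p=1$ and
\[
 \xi=x_1-R_1,\quad \eta=x_2-R_2,\quad z=(x_3,\dots,x_N).
\]
For $N=2$ the variable $z$ is absent. If $M=1$ and $N\ge3$, put $p=2$
and
\[
 \xi=x_1-R_1,\quad \eta=\frac{x_2-x_3}{\sqrt2},\quad
 z=\Big(\frac{x_2+x_3}{\sqrt2},x_4,\dots,x_N\Big).
\]
Let $z$ vary in a small ball $U$, chosen so that no further collision
occurs for $\xi=\eta=0$ and $z\in\overline U$. In this section
\[
 r=|\xi|,\quad s=|\eta|,\quad \varrho=\sqrt{r^2+s^2},\quad
 \Delta=\Delta_\xi+\Delta_\eta,\quad \theta=\varrho\,\partial_\varrho .
\]
For small $\varrho$, equation \eqref{eigen} reads
\begin{equation}\label{loc}
 \Delta\psi=\Big(\frac ar+\frac bs+W-\Delta_z\Big)\psi ,
\end{equation}
with real constants $a,b\ne0$ and a real analytic function
$W(\xi,\eta,z)$.

Let $W=\sum_jW_j$ be the Taylor expansion in $(\xi,\eta)$. We use two
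of its properties. First, every term which depends on $\eta$ has degree
at least $p$ in $\eta$, since for $p=2$ the function $W$ is even in
$\eta$. Secondly, the part of bidegree $(1,p)$ is
\begin{equation}\label{q}
 q(\xi,\eta)=c\,(\xi\cdot\nabla_X)(\eta\cdot\nabla_X)^p|X|^{-1},
 \qquad c\ne0,
\end{equation}
with $X=R_2-R_1$ or $X=\frac12(x_2+x_3)-R_1$, respectively. For each
$z$, the polynomial $q$ is non-zero, and harmonic in $\xi$ and in $\eta$
separately.

\begin{prop}\label{prop:local}
Let $\psi$ be a real solution of \eqref{eigen}. Let $F$ be a polynomial
whose coefficients are analytic functions of $(\xi,\eta,r,s,z)$ near
$\{0\}\times\overline U$, and do not all vanish identically when
$r=|\xi|$ and $s=|\eta|$.

Then $F(\psi,\theta\psi,\dots,\theta^m\psi)$ does not vanish
identically near $\{0\}\times U$.
\end{prop}

This implies Theorem~\ref{thm:main}. Indeed, if $\psi$ is
differentially algebraic, so are its real and imaginary parts, and we
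may take $\psi$ real. The functions $\theta^j\psi$ lie in a field of
finite transcendence degree, so they satisfy a polynomial relation with
constant coefficients.

\subsection{Formal solutions}
Say that a function has \emph{degree $n$} if it is $\varrho^n$ times a
polynomial in $\ln\varrho$ with coefficients in
$C^\infty(U;W^{2,2}(\Sp^5))$. A \emph{regular formal solution} is a
formal sum $\varphi=\sum_{n\ge0}\varphi_n$, with $\varphi_n$ of degree
$n$, such that
\begin{equation}\label{rec}
 \Delta\varphi_n=\Big(\frac ar+\frac bs\Big)\varphi_{n-1}
 -\Delta_z\varphi_{n-2}+\sum_{j\ge0}W_j\varphi_{n-2-j}.
\end{equation}
Terms with negative index are zero. We write $\ord\varphi$ for the
first $n$ with $\varphi_n\not\equiv0$. We shall use repeatedly that a
function of degree $n\ge0$ which is harmonic in $\R^6\setminus\{0\}$ is
a homogeneous polynomial, since the singularity at $0$ is removable.

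\begin{lemma}\label{lem:exp}
There is a real regular formal solution $\hat\psi=\sum\psi_n\ne0$ such
that $\psi\sim\sum\psi_n$ as $\varrho\to0$ along every ray with
$rs\ne0$, for every $z\in U$. The operator $\theta$ may be applied to
this expansion any number of times.
\end{lemma}

\begin{proof}
We use Kondrat'ev's method \cite{Kondratev}. The potential $a/r+b/s$ is
independent of $z$ and infinitesimally bounded with respect to the
Laplacian. Difference quotients therefore show that all $z$-derivatives
of $\psi$ are in $W^{2,2}_{\rm loc}$ near $\{0\}\times U$.

Put $t=-\ln\varrho$, and let $K^j_\sigma$ be the space of functions $u$
such that
$\varrho^{-\sigma}u\in C^\infty(U;W^{j,2}((t_0,\infty)\times\Sp^5))$
for some $t_0$. By Hardy's inequality, $\psi\in K^2_{-3/2}$, and
$\varrho^2$ times the operator on the right of \eqref{loc} maps
$K^2_\sigma$ to $K^0_{\sigma+1}$. We have
$\varrho^2\Delta=\theta(\theta+4)+\Delta_{\Sp^5}$. In the half-plane
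${\rm Re}\,\zeta>-2$, the only singularities of
$(\zeta(\zeta+4)+\Delta_{\Sp^5})^{-1}$ are simple poles at
$\zeta=0,1,2,\dots$. The Mellin transform thus gives the following two
standard facts.
\begin{enumerate}
\item[(a)] If $f$ is $\varrho^n$ times a polynomial in $\ln\varrho$
with coefficients in $C^\infty(U;L^2(\Sp^5))$, then
$\varrho^2\Delta u=f$ has a solution of degree $n$.
\item[(b)] If $n\ge-1$, $u\in K^2_{n-1/2}$ and
$\varrho^2\Delta u\in K^0_{n+1/2}$, then $u-P\in K^2_{n+1/2}$ for a
homogeneous harmonic polynomial $P$ of degree $n$, smooth in $z$. For
$n=-1$ we have $P=0$.
\end{enumerate}
In particular $\psi\in K^2_{-1/2}$. Suppose that
$\psi_0,\dots,\psi_{n-1}$ satisfy \eqref{rec} and that
$\psi-\sum_{j<n}\psi_j\in K^2_{n-1/2}$. By (a), the $n$-th equation
\eqref{rec} has a real solution $\psi_n'$. Applying (b) to
$\psi-\sum_{j<n}\psi_j-\psi_n'$ and putting $\psi_n=\psi_n'+P$
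completes the induction.

In closed cones on which $rs\ne0$, rescaled interior elliptic estimates
turn the remainder bounds into pointwise bounds for all derivatives.

Finally, if $\hat\psi=0$, then $\psi$ vanishes to infinite order at a
point. This is excluded by strong unique continuation, which holds for
$W^{2,2}_{\rm loc}$-solutions of many-body Schr\"odinger equations with
one- and two-body potentials in $L^{2+\epsilon}_{\rm loc}(\R^3)$
\cite{Garrigue}.
\end{proof}

Next we separate the angles. Let $Y$ run through a basis of real
polynomials which are harmonic and homogeneous in $\xi$ and in $\eta$
separately, and denote the bidegree of $Y$ by $(\ell,\ell')$. Put
\[
 \tau=r/s,\qquad L=\ln s,\qquad d=n-\ell-\ell'.
\]
Each term of a regular formal solution is a \emph{finite} sum
\begin{equation}\label{sector}
 \varphi_n=\sum_{Y:\ \ell+\ell'\le n}Y(\xi,\eta)\,s^d\,
 f_{n,Y}(\tau,L,z),
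\end{equation}
with $f_{n,Y}$ polynomial in $L$. Indeed, by induction the right side
of \eqref{rec} has no component with $\ell+\ell'>n$. The corresponding
component of $\varphi_n$ is then a harmonic polynomial of degree $n$,
and hence zero. We call $f_{n,Y}$ the $Y$-component of $\varphi_n$.

A direct calculation gives $\Delta(Ys^df(\tau))=Ys^{d-2}\cL_nf$, where
\begin{equation}\label{Ln}
\begin{split}
 \cL_nf={}&(1+\tau^2)f''
 +\Big(\frac{2\ell+2}\tau-2(d+\ell')\tau\Big)f'\\
 &+d(d+2\ell'+1)f.
\end{split}
\end{equation}
We take the base point $\tau=1/2$. Let $\gamma'$ be the circle
$|\tau|=1/2$, and let $\gamma$ run straight towards $i$, encircle it,
and return. By Lemma~\ref{lem:ode} in the appendix, $\cL_n$ has a
fundamental system of Laurent polynomials. Solving \eqref{rec} by
variation of constants, in descending powers of $L$, we obtain
\begin{equation}\label{class}
 f_{n,Y}\in\cU[L]\otimes C^\infty(U).
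\end{equation}

By a \emph{formal solution} we mean any solution of \eqref{rec} of the
form \eqref{sector}, \eqref{class}, regular or not. In components,
\eqref{rec} has coefficients which are rational in $\tau$ and
independent of $L$. Hence $D$, $D'$ and $\partial_L$ map formal
solutions to formal solutions. On the $n$-th term,
$\partial_L=\theta-n$. So $\partial_L$ also preserves regularity.

\subsection{Logarithms must occur}
Let $\cP$ be the algebra of polynomials in $\xi,\eta,r,s$ with
coefficients in $C^\infty(U)$. It is spanned by the functions
$Yr^jsk$ written as $Yr^js^k$ with $j,k\ge0$, and
\begin{equation}\label{mono}
\begin{split}
 \Delta(Yr^js^k)={}&j(j+2\ell+1)\,Yr^{j-2}s^k\\
 &+k(k+2\ell'+1)\,Yr^js^{k-2}.
\end{split}
\end{equation}
Looking at the lowest power of $r$, we see that $\Delta$ is injective
on the elements of $\cP$ which contain only odd powers of $r$. The same
holds for $s$.

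At a single collision $\psi$ is an analytic function of the coordinates
and the distance \cite{FHHS09}. The next lemma shows that the analogous
statement at our double collision fails, whatever the order to which
$\psi$ vanishes there.

\begin{lemma}\label{lem:nopoly}
If $\varphi\ne0$ is a regular formal solution, then
$\varphi_n\notin\cP$ for some $n$.
\end{lemma}

\begin{proof}
Suppose that all $\varphi_n\in\cP$. Put $n_0=\ord\varphi$, so that
$Q=\varphi_{n_0}$ is a harmonic polynomial.

\emph{Step 1: two projections.} For each $\ell$, \eqref{mono}
determines unique formal power series
$e_{\ell j}(r)=r^{2j}(1+a\beta_{\ell j}r+\cdots)$, $j\ge0$, such that
\[
 \Big(\Delta_\xi-\frac ar\Big)(Ye_{\ell j})
 =2j(2j+2\ell+1)\,Ye_{\ell,j-1}.
\]
Comparing the coefficients of $r^{2j-1}$, we find that
$b_{\ell j}=(2j+2\ell+3)\beta_{\ell j}$ satisfies
\[
 b_{\ell j}=\frac{2j+2\ell+3}{2j+2\ell+2}\cdot
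 \frac{2j\,b_{\ell,j-1}+1}{2j+1}.
\]
By induction on $j$, the numbers $b_{\ell j}$ are positive and
decreasing in $\ell$. Therefore
\begin{equation}\label{beta}
 \beta_{\ell j}>\beta_{\ell+1,j}\qquad\text{for all }\ell,j\ge0.
\end{equation}

On formal series in the $Yr^js^k$, $j,k\ge-1$, define a projection
$\pi_1$, acting only on the variable $\xi$, by
\[
 \pi_1(Ye_{\ell j})=0,\qquad \pi_1(Yr^{2j-1})=Yr^{2j-1}\qquad(j\ge0).
\]
Its kernel is invariant under $\Delta_\xi-a/r$, and
\begin{equation}\label{pi}
 \pi_1(Yr^{2j})=-a\beta_{\ell j}\,Yr^{2j+1}+\text{higher order}.
\end{equation}
Define $\pi_2$ in the same way in the variable $\eta$, with $b$ in
place of $a$.

Multiplication by $W$ preserves the parity of the powers of $r$ and of
$s$. By \eqref{pi} and the first property of $W$, the commutators
$[\pi_1,W]$, $[\pi_2,W]$ and $[\pi_1,[\pi_2,W]]$ therefore raise the
order by at least $2$, $p+1$ and $p+3$, respectively.

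\emph{Step 2: a solvability condition.} Apply $\pi_j$ to equation
\eqref{loc} for $\varphi$. By the invariance of $\ker\pi_j$, we get
\[
 \Delta\pi_j\varphi+(\text{terms of order}\ge\ord\pi_j\varphi-1)
 =[\pi_j,W]\varphi .
\]
The injectivity noted after \eqref{mono} now gives
$\ord\pi_1\varphi\ge n_0+4$ and $\ord\pi_2\varphi\ge n_0+p+3$.
Similarly, $\chi=\pi_1\pi_2\varphi$ satisfies
\begin{multline*}
 \Delta\chi+(\text{terms of order}\ge\ord\chi-1)\\
 =[\pi_1,W]\pi_2\varphi+[\pi_2,W]\pi_1\varphi
  +[\pi_1,[\pi_2,W]]\varphi .
\end{multline*}
The first two terms on the right have order at least $n_0+p+5$. The
third has order at least $n_0+p+3$. Its part $g$ of that degree is the
part of the same degree of $[\pi_1,[\pi_2,q]]Q$. Using injectivity once
more, we conclude that for each $z$,
\begin{equation}\label{solv}
 g\in\Delta\big(rs\,\C[\xi,\eta]\big).
\end{equation}

\emph{Step 3: the condition fails.} Fix $z$ with $Q\ne0$. Among the
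bidegrees $(\ell,\ell')$ of the harmonics occurring in $Q$, choose one
with $\ell+\ell'$ maximal. Since $\Delta Q=0$, formula \eqref{mono}
shows that the corresponding part of $Q$ is
\[
 Y_0\sum_{j=0}^m(-1)^jc_j\,r^{2j}s^{2(m-j)},\qquad c_j>0,
\]
where $2m=n_0-\ell-\ell'$, and $Y_0\ne0$ is separately harmonic of
bidegree $(\ell,\ell')$.

Let $Y_1$ be the separately harmonic polynomial congruent to $qY_0$
modulo $r^2$ and $s^2$. The ring $\C[\xi,\eta]/(r^2,s^2)$ is an integral
domain, so $Y_1\ne0$. By maximality, no other part of $Q$ contributes
harmonics of bidegree $(\ell+1,\ell'+p)$ to $g$. Put
$u_j=Y_1r^{2j+1}s^{2(m-j)+1}$ for $-1\le j\le m+1$. By \eqref{pi}, the
part of $g$ with this bidegree is
\begin{equation}\label{g}
 ab\sum_{j=0}^m(-1)^jc_j\,(\beta_{\ell j}-\beta_{\ell+1,j})
 (\beta_{\ell',m-j}-\beta_{\ell'+p,m-j})\,u_j .
\end{equation}
By \eqref{solv} and \eqref{mono}, it is a linear combination of
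\[
 \Delta(s^2u_j)=A_ju_{j-1}+B_ju_j,\qquad 0\le j\le m+1,
\]
where $A_j,B_j>0$. These vectors are annihilated by a linear functional
$\Lambda$ with $(-1)^j\Lambda(u_j)>0$ for all $j$. By \eqref{beta},
$\Lambda$ does not annihilate \eqref{g}. This is a contradiction.
\end{proof}

Denote by $\nu(\varphi)$ the first $n$ with $\varphi_n\notin\cP$, and
put $\nu(0)=\infty$.

\begin{lemma}\label{lem:first}
Let $\varphi\ne0$ be a real regular formal solution, and let
$\nu=\nu(\varphi)$.

Then $\nu\ge\ord\varphi+2$ and $D\varphi_\nu\ne0$. Each component of
$D\varphi_\nu$ has the form $c(z)y_\nu(\tau)$, with $y_\nu$ as in
Lemma~\ref{lem:ode}.
\end{lemma}

\begin{proof}
Let $Q$ be the leading term of $\varphi$. The map
$P\mapsto r\Delta(rP)$ is injective on the homogeneous polynomials in
$(\xi,\eta)$ of a given degree, and hence bijective. The same holds with
$s$ in place of $r$. So $\Delta u=(a/r+b/s)Q$ has a homogeneous
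solution in $\cP$. It differs from the second term of $\varphi$ by a
harmonic polynomial. This proves $\nu\ge\ord\varphi+2$.

For $n=\nu$, the right side of \eqref{rec} is homogeneous and belongs to
$r^{-1}\cP+s^{-1}\cP$. Hence $P=\partial_L\varphi_\nu$ is a harmonic
polynomial, and $\varphi_\nu-P\ln s$ is homogeneous. Fix $z$, and let
$f(\tau)$ be a component of the latter function. Then $\cL_\nu f$ is a
Laurent polynomial with at most a simple pole at $0$. By \eqref{power}
below, this equation has a solution holomorphic at $0$. The function $f$
differs from it by a combination of the solutions $v_\nu$ and $w_\nu$
of Lemma~\ref{lem:ode}. Since $Yw_\nu$ behaves like $r^{-\ell-1}$,
regularity excludes $w_\nu$. So $f$ is holomorphic at $0$. By
Lemma~\ref{lem:ode}(ii), $Df$ is a multiple of $y_\nu$.

Suppose that $D\varphi_\nu=0$. Then each $f$ is holomorphic at $i$, and,
being real on the real axis, also at $-i$. So $f$ is entire. It has
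polynomial growth by \eqref{varconst}, and is therefore a polynomial.
Now interchange the roles of $r$ and $s$. The preceding paragraph shows
that, for $r=1$, the coefficient of each $Y$ in
\[
 \varphi_\nu-P\ln r=\sum_YY\,s^df(r/s)+P\ln(s/r)
\]
is holomorphic at $s=0$. This forces $P=0$ and $\deg f\le d$. Thus
$\varphi_\nu\in\cP$, a contradiction.
\end{proof}

\subsection{Proof of Proposition~\ref{prop:local}}
Put $\nu=\nu(\hat\psi)$. Every real regular formal solution $\varphi$
satisfies $\ord\partial_L\varphi\ge\nu(\varphi)$. Hence
Lemma~\ref{lem:first} gives $\nu(\partial_L^j\hat\psi)\ge\nu+2j$ for
all $j$. We claim that every product $A$ of $k\ge1$ factors $D$ or $D'$
satisfies
\begin{equation}\label{weight}
 \ord\big(A\,\partial_L^j\hat\psi\big)\ge\nu+2j+k-1
 \qquad\text{for all }j\ge0.
\end{equation}
For $k=1$ this holds because $D$ and $D'$ annihilate $\cP$. Assume it
for $k$, and consider the term of $A\partial_L^j\hat\psi$ with index
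$n=\nu+2j+k-1$. It is independent of $L$, by \eqref{weight} for $j+1$.
Its components therefore solve $\cL_nf=0$. So they are Laurent
polynomials, and are annihilated by $D$ and $D'$. This proves
\eqref{weight}.

Take $j=0$ and $n=\nu+k-1$. By \eqref{weight} for $j=1$, the terms of
$A\hat\psi$ with indices $n$ and $n+1$ are both independent of $L$. By
\eqref{rec}, their $Y$-components $f_n,f_{n+1}$ satisfy
\begin{equation}\label{step}
 \cL_nf_n=0,\qquad \cL_{n+1}f_{n+1}=\Big(\frac a\tau+b\Big)f_n .
\end{equation}

By Lemma~\ref{lem:first} we can choose $Y$, and a non-empty open set
$U'\subset U$, such that the $Y$-component of $D\psi_\nu$ is a non-zero
multiple of $y_\nu$ for $z\in U'$. For such $z$, \eqref{step} and
Lemma~\ref{lem:ode} give the following for all $k\ge1$.
\begin{enumerate}
\item[(a)] The $Y$-component of $D^k\psi_{\nu+k-1}$ is a non-zero
multiple of $y_{\nu+k-1}$, by induction on $k$.
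\item[(b)] The $Y$-component of $D'D^k\psi_{\nu+k}$ is a non-zero
multiple of $v_{\nu+k}$.
\item[(c)] For every product $A$ of $k$ factors, the $Y$-component of
$DA\psi_{\nu+k}$ is a multiple of $y_{\nu+k}$.
\end{enumerate}
Now $\delta_k$ equals $(-1)^kD'D^k$ plus a linear combination of
products $DA$. Since $v_{\nu+k}$ and $y_{\nu+k}$ are linearly
independent, it follows that $\delta_k\psi_{\nu+k}\ne0$ for all $k\ge1$
and $z\in U'$.

Substitute $\xi=x\tau\omega_1$, $\eta=x\omega_2$, $r=x\tau$ and $s=x$,
with fixed $\omega_1,\omega_2\in\Sp^2$ and $z\in U'$. This turns
$\hat\psi$ into a series $y\in\cU[L][[x]]$, and $F$ into a polynomial
with coefficients in $\C[\tau][[x]]$. For almost all
$(\omega_1,\omega_2,z)$, this polynomial is non-zero and
$\delta_ky\ne0$ for all $k\ge1$. If $\psi$ satisfied the equation
$F=0$, then so would $y$, by Lemma~\ref{lem:exp} and the uniqueness of
asymptotic expansions. This contradicts Proposition~\ref{prop:crit},
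and proves Proposition~\ref{prop:local} and
Theorem~\ref{thm:main}.\qed

\section{Proof of transcendence for two-electron atoms}\label{sec:he}

Let $\psi$ be as in Theorem~\ref{thm:helium}, with the nucleus of charge
$Z$ at the origin. We now write
\[
 s=|x_1|,\quad r=|x_2|,\quad \omega_j=x_j/|x_j|,\quad
 \omega=(\omega_1,\omega_2).
\]
The thresholds are $0$ and the hydrogenic eigenvalues. Since
$\alpha_0^2\ne|E|$, there is an integer $n\ge1$ such that
\[
 \kappa^2+E=-\lambda^2/4,\qquad\text{where }\
 \kappa=\alpha_0,\quad \lambda=Z/n .
\]
Put $\mu=(Z-1)/(2\kappa)$ and $\varpi(s)=s^\mu e^{-\kappa s}$.

\subsection{The expansion at infinity}
The eigenspace of $H$ is finite dimensional and rotation invariant.
Hence $u(s)=s\,\psi(s\omega_1,x_2)$ takes its values in the subspace
$\mathfrak h\subset L^2(\Sp^2\times\R^3)$ on which the total angular
momentum is below some fixed bound. It satisfies
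\begin{equation}\label{radial}
 -u''+\Big(\kappa^2-\frac{Z-1}s+h+B(s)\Big)u=0,
\end{equation}
where
\[
 h=-\Delta_2-\frac Zr+\frac{\lambda^2}4,\qquad
 B(s)=-\frac{\Delta_{\omega_1}}{s^2}
      +\frac1{|s\omega_1-x_2|}-\frac1s .
\]
Let $\cV_d$ consist of the elements $e^{-\lambda r/2}P$ of
$\mathfrak h$, where $P$ is a polynomial in $(\omega_1,x_2,r)$ of degree
at most $d$ in $(x_2,r)$. This space is finite dimensional. The non-zero
elements of $\ker h$ have this form, with degree exactly $n-1$.

The following lemma is proved by standard asymptotic integration. For
positive ground states, the leading term in this region is studied in
\cite{AHHM,LS,Goto}.

\begin{lemma}\label{lem:inf}
Possibly after exchanging the two electrons,
\begin{equation}\label{expinf}
 s\,\psi\sim\varpi(s)\sum_{k\ge0}s^{-k}\Phi_k(\omega_1,x_2),
 \qquad s\to\infty,
\end{equation}
with $\Phi_k\in\cV_{n-1+k}$ and $0\ne\Phi_0\in\ker h$. The expansion
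holds with all derivatives, uniformly for $x_2$ in compact subsets of
$\R^3\setminus\{0\}$.
\end{lemma}

\begin{proof}
\emph{Step 1: formal series.} On each $\cV_d$, the multipole expansion
gives $B(s)\sim\sum_{j\ge2}s^{-j}B_j$ in the norm of $\mathfrak h$, with
$B_j\cV_d\subset\cV_{d+j-1}$. The series \eqref{expinf} solves
\eqref{radial} formally if
\begin{equation}\label{Phi}
\begin{split}
 h\Phi_k={}&2\kappa(k-1)\Phi_{k-1}+(\mu-k+2)(\mu-k+1)\Phi_{k-2}\\
 &-\sum_{j\ge2}B_j\Phi_{k-j}.
\end{split}
\end{equation}
The operator $rh$ maps $\cV_{d+1}$ to itself, and is symmetric for the
weight $1/r$. So if $f\in\cV_d$ is orthogonal to $\ker h$, then
$h\Phi=f$ has a solution in $\cV_{d+1}$. For $k\ge2$, we make the right
side of \eqref{Phi} orthogonal to $\ker h$ by adding an element of
$\ker h$ to $\Phi_{k-1}$. Thus each $\Phi_0\in\ker h$ gives a formal
solution. Its partial sum $u_K$ over $k\le K+1$ solves \eqref{radial} up
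to an error $O(s^{-K-2}\varpi)$.

\emph{Step 2: an estimate.} Let $v$ solve \eqref{radial} with right
side $f=O(\varpi)$, and assume that $\|v(s)\|=O(e^{-\beta s})$ for all
$\beta<\kappa$. The function $u$ has this decay by
\cite[Theorem~1.4]{FHHS}, which bounds the exponential rate of the
spherically averaged density by $-2\alpha_0$. Put
\[
 y=\|v\|/\varpi,\qquad g=s^{-2}y+\|f\|/\varpi .
\]

Let $\Pi$ be the spectral projection of $h$ for $(-\infty,0]$. It has
finite rank on $\mathfrak h$. Moreover $\|B(s)\Pi\|=O(s^{-2})$ and
$B(s)\ge-1/s$. As in \cite{HH}, it follows that
$\sigma=\|(1-\Pi)v\|$ satisfies
\[
 -\sigma''+\kappa_+^2\sigma\le C\varpi g
\]
in the sense of distributions, for large $s$ and some $\kappa_+>\kappa$.
The components of $\Pi v$ in an eigenbasis of $h$ satisfy
\[
 -v_j''+\Big(\kappa_j^2-\frac{Z-1}s\Big)v_j=O(\varpi g),
 \qquad 0<\kappa_j\le\kappa .
\]
The homogeneous equation has Whittaker solutions which behave like
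$e^{\pm\kappa_js}$ times powers of $s$. Let $\varpi_1\sim\varpi$ be the
decaying one for $\kappa_j=\kappa$.

We estimate $\sigma$ by the maximum principle, and the $v_j$ by
variation of constants. By the decay of $v$, all constants can be
integrated from infinity, except the coefficient $c(s)\in\ker h$ of
$\varpi_1$. For some $\delta>0$ and all $s\ge s_0$, we obtain
\begin{equation}\label{lev}
\begin{gathered}
 \frac{\|v(s)-\varpi_1(s)c(s)\|}{\varpi(s)}\le C_0e^{-2\delta s}
 +C\int_{s_0}^\infty e^{-2\delta|s-t|}g(t)\,dt,\\
 \|c'(s)\|\le Cg(s).
\end{gathered}
\end{equation}
Here $C$ and $\delta$ are independent of the large number $s_0$, while
$C_0$ may depend on $s_0$ and $v$.

\emph{Step 3: the expansion.} Take $v=u$ and $f=0$. For
$0<\epsilon<\delta$, the number
$S_\epsilon=\sup_{s\ge s_0}e^{-\epsilon s}y(s)$ is finite. By
\eqref{lev}, $S_\epsilon\le C_1+Cs_0^{-1}S_\epsilon$, with $C_1$
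independent of $\epsilon$. Choosing $s_0$ large, we see that $y$ is
bounded. Therefore $c(s)$ has a limit $\Phi_0$.

Now take $v=u-u_K$, with $u_K$ built from this $\Phi_0$. Then $y\to0$,
so $c(\infty)=0$, and \eqref{lev} gives
\[
 y(s)\le C_0e^{-2\delta s}
 +C\int_{s_0}^\infty e^{-2\delta(s-t)_+}g(t)\,dt .
\]
Let $m$ be a bounded increasing weight on $[s_0,\infty)$ with
$(\ln m)'\le\delta$. Multiplying by $m(s)$ and absorbing the term with
$y$, we get
\begin{equation}\label{weighted}
 \sup_{s\ge s_0}my\le 2C_0\,m(s_0)
 +2C\int_{s_0}^\infty m\,\|f\|/\varpi\,dt .
\end{equation}
Take $m=\min(s,R)^K$ and $s_0\ge K/\delta$, and let $R\to\infty$. This
gives $y=O(s^{-K})$, so \eqref{expinf} holds in $\mathfrak h$. Interior
elliptic estimates on balls of fixed size give the pointwise statement.

\emph{Step 4: $\Phi_0\ne0$.} If $\Phi_0=0$, then \eqref{weighted}
applies to $v=u$, with $f=0$ and $m=e^{\delta\min(s,R)}$. It gives
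$\|u(s)\|=O(e^{-\delta s}\varpi)$. Suppose that this happens for both
electrons. Then $e^{(\kappa+\delta/2)|\bx|}\psi$ is square integrable on
the cone $\min_j|x_j|<\epsilon|\bx|$, for small $\epsilon$. Outside any
such cone, the potential is bounded below by $-C/|\bx|$. Since
$\kappa^2<|E|$, Agmon's estimate \cite{Agmon}, applied to $\psi$ cut off
to the complement of a smaller cone, shows that
$e^{\alpha|\bx|}\psi\in L^2(\R^6)$ for some $\alpha>\kappa$. This
contradicts $\kappa=\alpha_0$.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:helium}}
Define $\phi$ by
$\psi=e^{-\kappa s-\lambda r/2}s^{\mu-1}r^{n-1}\phi$, and put
$\Lambda=n(n-1)+\Delta_{\omega_2}$. The eigenvalue equation becomes
\begin{multline}\label{phi}
 \Big(\lambda\partial_r+2\kappa\partial_s
 +\frac1{|x_1-x_2|}-\frac1s\Big)\phi\\
 =\Big(\partial_r^2+\frac{2n}r\partial_r+\frac\Lambda{r^2}
 +\partial_s^2+\frac{2\mu}s\partial_s
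 +\frac{\mu(\mu-1)+\Delta_{\omega_1}}{s^2}\Big)\phi .
\end{multline}
By Lemma~\ref{lem:inf}, $\phi$ has an expansion in the monomials
$r^js^{-k}$ with $k\ge0$ and $1-n\le j\le k$. Put $\tau=r/s$. Writing
$r^js^{-k}=\tau^js^{-(k-j)}$, we rearrange this expansion as
\[
 \hat\phi=\sum_{m\ge0}s^{-m}a_m(\tau,\omega),
\]
where the $a_m$ are formal Laurent series in $\tau$. The rearrangement
respects products and derivatives. The series $a_0$ has no negative
powers, and $a_0(0,\omega)\not\equiv0$ because $\Phi_0\ne0$.

Let $w=(1-2\tau\,\omega_1\cdot\omega_2+\tau^2)^{1/2}$, so that
$|x_1-x_2|=sw$. Then \eqref{phi} gives, with $a_{-1}=0$,
\begin{multline}\label{transport}
 (\lambda-2\kappa\tau)\,a_m'+\Big(\frac1w-1-2\kappa m\Big)a_m\\
 =\Big(\partial_\tau^2+\frac{2n}\tau\partial_\tau
 +\frac\Lambda{\tau^2}+G_m\Big)a_{m-1}.
\end{multline}
Here $G_m$ is a polynomial in $\tau\partial_\tau$ and
$\Delta_{\omega_1}$ with constant coefficients. Since $\tau=0$ is an
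ordinary point of the operator on the left, the series $a_m$ converge.
They continue analytically along every path which avoids $0$,
$\lambda/2\kappa$ and the two zeros of $w$.

Restrict $\omega$ to a small open set $O$ on which $a_0(0,\omega)\ne0$
and $|\omega_1\cdot\omega_2|<1$. Choose a small positive base point, and
let $\gamma$ be the circle through it around $0$. Let $\gamma_1$ be a
loop around one zero of $w$; it changes $w$ into $-w$. Let $\gamma'$ be
$\gamma_1$, followed by $\gamma$, followed by the reverse of $\gamma_1$.

The germs $w$ and $a_0$ are holomorphic and non-zero at $\tau=0$, both
before and after continuation along $\gamma_1$. So they are fixed by $T$
and $T'$. The solutions of the homogeneous equation in
\eqref{transport} are the multiples of
$a_0(\lambda-2\kappa\tau)^{-m}$. Continuation commutes with
differentiation in $\omega$. By induction, $a_m(\cdot,\omega)$ therefore
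has depth at most $m$. Moreover, $D$ and $D'$ map solutions of
\eqref{transport} with coefficients in $\cU$ to such solutions. Since
the $a_m$ are meromorphic at $0$,
\begin{equation}\label{Dzero}
 D\hat\phi=0 .
\end{equation}

Say that a solution $(\chi_j)$ of \eqref{transport} has \emph{order $m$}
if $\chi_j=0$ for $j<m$, and $\chi_m(\cdot,\omega)\ne0$ for all
$\omega\in O$. We compute its first logarithm at $\tau=0$, on a branch
with $w(0)=\epsilon\in\{1,-1\}$. The $m$-th equation gives
\[
 \chi_m=c(\omega)\big(1+\sigma\tau+O(\tau^2)\big),\qquad
 \sigma=\frac{2\kappa m+1-\epsilon}\lambda ,
\]
where $c$ has no zeros. Up to a holomorphic function, the right side of
the next equation is
$\tau^{-2}\Lambda c+\tau^{-1}\sigma(2n+\Lambda)c$. Hence
\[
 \chi_{m+1}=\frac\alpha\tau+\beta\,(1+O(\tau))\ln\tau
 +\text{holomorphic}.
\]
The coefficients of $\tau^{-2}$ and $\tau^{-1}$ give
\[
 -\lambda\alpha=\Lambda c,\qquad
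 \lambda\beta-\lambda\sigma\alpha=\sigma(2n+\Lambda)c .
\]
Therefore
\begin{equation}\label{log}
 \beta=\frac{2n\,(2\kappa m+1-\epsilon)}{\lambda^2}\,c ,
\end{equation}
and this vanishes only when $m=0$ and $\epsilon=1$.

With $m=0$ and $\epsilon=-1$, formula \eqref{log} shows that
$D'\hat\phi$ has order $1$. With $m\ge1$ and $\epsilon=1$, it shows that
$D$ maps solutions of order $m$ to solutions of order $m+1$. Together
with \eqref{Dzero}, this gives
\begin{equation}\label{nonzero}
 \delta_k\hat\phi=D^kD'\hat\phi\ne0
 \qquad\text{for all }k\ge0\text{ and }\omega\in O.
\end{equation}

Suppose that $\psi$ is differentially algebraic. Then so is $\phi$.
Hence, with $\theta=-r\partial_r-s\partial_s$, we have
$F(\phi,\theta\phi,\dots,\theta^m\phi)=0$ for a non-zero polynomial $F$
with constant coefficients. By Lemma~\ref{lem:inf}, $\hat\phi$ satisfies
the same equation. In the variables $\tau$ and $x=1/s$ we have
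$\theta=x\partial_x$. So for any $\omega\in O$, this contradicts
\eqref{nonzero} and Proposition~\ref{prop:crit}.
Theorem~\ref{thm:helium} is proved.\qed

\appendix
\section{}\label{app:ode}

Fix $\ell,\ell'\ge0$ and real $a,b\ne0$. Let $\cL_n$, $D$ and $D'$ be as
in Section~\ref{sec:double}. With $d=n-\ell-\ell'$,
\begin{equation}\label{power}
 \cL_n\tau^j=j(j+2\ell+1)\,\tau^{j-2}+(d-j)(d-j+2\ell'+1)\,\tau^j .
\end{equation}

\begin{lemma}\label{lem:ode}
For each $n\ge\ell+\ell'$ there is a Laurent polynomial $y_n$, with even
part $v_n$ and odd part $w_n$, which has the following properties.
\begin{enumerate}
\item[\rm(i)] The functions $v_n,w_n$ form a fundamental system of
$\cL_nf=0$. At $0$, $v_n$ is holomorphic and $w_n$ has a pole of order
$2\ell+1$.
\item[\rm(ii)] If $\cL_nf$ is a Laurent polynomial, then $Df\in\C y_n$.
If moreover $Df=0$, then $f$ is holomorphic at $i$.
\item[\rm(iii)] If $n>\ell+\ell'$ and $\cL_nf=(a/\tau+b)y_{n-1}$, then
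$Df$ is a non-zero multiple of $y_n$, and $D'f$ is a non-zero multiple
of $v_n$.
\end{enumerate}
\end{lemma}

\begin{proof}
Define $y_n$ by
\[
 s^dy_n(r/s)=\Big(\frac1r\partial_r\Big)^{\ell+1}
 \Big(\frac1s\partial_s\Big)^{\ell'+1}(r-is)^{n+\ell+\ell'+4}.
\]
The operator $r^{-1}\partial_r$ intertwines
$\partial_r^2+kr^{-1}\partial_r$ with
$\partial_r^2+(k+2)r^{-1}\partial_r$. Hence $\cL_ny_n=0$. At $i$, the
function $y_n$ has a zero of order exactly $n+2$. Also,
$\tau^{2\ell+1}y_n$ is a polynomial of degree at most
$n+\ell+\ell'+2<2(n+2)$. The exponents of $\cL_n$ at $-i$ are $0$ and
$n+2$, so $y_n(-i)\ne0$. Thus $y_n$ and
$\tilde y_n(\tau)=y_n(-\tau)$ are linearly independent solutions. The
exponents at $0$ are $0$ and $-2\ell-1$, and (i) follows by parity.

The Wronskian is a multiple of $\tau^{-2\ell-2}(1+\tau^2)^{n+1}$. For
any fundamental system $f_1,f_2$, the solutions of $\cL_nf=g$ are
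therefore
\begin{equation}\label{varconst}
 f=C\Big(f_1\int f_2\,g\,m\,d\tau-f_2\int f_1\,g\,m\,d\tau\Big),
 \quad m=\frac{\tau^{2\ell+2}}{(1+\tau^2)^{n+2}},
\end{equation}
with a constant $C\ne0$. If $g$ is a Laurent polynomial, we obtain $Df$
and $D'f$ by replacing each integral by $2\pi i$ times the residue of
its integrand at $i$ and at $0$, respectively.

Take $(f_1,f_2)=(y_n,\tilde y_n)$. At $i$, the function $y_ngm$ is
holomorphic, and $\tilde y_ngm$ has a pole of order at most $n+2$. This
proves (ii). Now let $g=(a/\tau+b)y_{n-1}$. Since $a/i+b\ne0$, the pole
of $\tilde y_ngm$ at $i$ has order exactly one. Hence $Df\ne0$.

To compute $D'f$, take $(f_1,f_2)=(v_n,w_n)$. The function $v_ngm$ is
holomorphic at $0$. By parity, only the part
$aw_{n-1}/\tau+bv_{n-1}$ of $g$ contributes to the residue of $w_ngm$,
and $w_nv_{n-1}m$ is holomorphic at $0$. Thus $D'f$ is a non-zero
constant times
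\begin{equation}\label{res}
 v_n\,\Res_{\tau=0}\big(\tau^{2\ell+1}w_{n-1}\,w^*\big),
 \qquad w^*=(1+\tau^2)^{-n-2}w_n .
\end{equation}
By the Kelvin transformation in $\R^6$, $\cL_{-n-4}w^*=0$. By
\eqref{power}, the Laurent coefficients of $w_{n-1}$ and of $w^*$
satisfy
\[
 (j+2)(j+2\ell+3)\,c_{j+2}=-(e-j)(e-j+2\ell'+1)\,c_j ,
\]
with $e=d-1$ and $e=d-2n-4$, respectively. Let $-2\ell-1\le j\le-3$.
The factor of $c_{j+2}$ is then negative. The two brackets on the right
are both positive for $w_{n-1}$, and both negative for $w^*$. So in each
of these two functions, the coefficients of
$\tau^{-2\ell-1},\tau^{-2\ell+1},\dots,\tau^{-1}$ are positive multiples
of the first one. Only these coefficients enter the residue in
\eqref{res}, which is therefore non-zero.
\end{proof}

\end{document}
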